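# Fundamental groups of complements of branch curves and the conjectures of Auroux, Donaldson, Katzarkov and Yotov

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the fundamental group of the affine complement of the branch curve of a general projection $X\to\mathbb P^2$, for every smooth projective surface $X$ and every 3-jet ample line bundle. We also determine the stabilized group for every compact symplectic 4-manifold in high degree. This proves Conjectures 1.3 and 1.6 of Auroux, Donaldson, Katzarkov and Yotov. The starting point is that the quotient of the braid group $B_4$ by commutators of transversal half-twists is the fundamental group of the discriminant complement of the fat point $\xi^2=\eta^2=0$.

## 1. Introduction

### 1.1 Setting

We consider two kinds of branched covers $f:X\to\mathbb P^2$, with $X$ connected.

**Algebraic case.** Here $X$ is a smooth complex projective surface, $L$ is a line bundle, and $V\subset H^0(X,L)$ satisfies:

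> **(H)** For all distinct $p,q,r\in X$, the map $V\to L\otimes\mathcal O_X/I$ is onto for $I=\mathfrak m_p^4,\ \mathfrak m_p^3\mathfrak m_q,\ \mathfrak m_p^2\mathfrak m_q^2,\ \mathfrak m_p^2\mathfrak m_q\mathfrak m_r$.

We call these conditions (H4), (H31), (H22) and (H211). They hold for the complete system of a 3-jet ample bundle, for instance $A^{\otimes k}$ with $A$ very ample and $k\ge3$. The map $f$ is given by three general elements of $V$. Its degree $n=L^2$ is at least $8$, because $\dim V\ge10$.

**Symplectic case.** Here $(X,\omega)$ is a closed symplectic 4-manifold with $[\omega]/2\pi$ integral, and $c_1(L)=k[\omega]/2\pi$ with $k\gg0$. The map $f$ is the approximately holomorphic cover of degree $n=L^2$ constructed in [Au2, AK].

In both cases, let $R\subset X$ be the ramification curve and $D=f(R)$ the branch curve. Let $\mathbb C^2$ be the complement of a general line $\ell_\infty$, and put $C=f^{-1}(\ell_\infty)$.

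The meridians of $D$ in $\pi_1(\mathbb C^2-D)$ are the *geometric generators*. The monodromy $\theta:\pi_1(\mathbb C^2-D)\to \mathfrak S_n$ sends them to transpositions, and the linking number $\delta$ sends them to $1$. Two of them are *disjoint* if their transpositions have no common letter, and *adjacent* if they have exactly one.

Let $\mathcal K$ be the normal subgroup generated by the commutators of disjoint geometric generators. Following [ADKY], the *stabilized group* and its *reduced subgroup* are
$$G=\pi_1(\mathbb C^2-D)/\mathcal K,\qquad G^0=\ker\big((\theta,\delta):G\to \mathfrak S_n\times\mathbb Z\big).$$
Put
$$\Lambda=\{(L\cdot\alpha,\ (K_X+3L)\cdot\alpha):\alpha\in H_2(X,\mathbb Z)\}\subset\mathbb Z^2.$$

Auroux, Donaldson, Katzarkov and Yotov made the following conjectures.

* **[ADKY, Conjecture 1.3].** For a projective surface and a high power of an ample bundle, $\mathcal K=1$.
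* **[ADKY, Conjecture 1.6].** For a simply connected symplectic $X$ and $k\gg0$, $\operatorname{Ab}G^0\cong(\mathbb Z^2/\Lambda)\otimes\mathcal R_n$, and $[G^0,G^0]$ is a quotient of $(\mathbb Z/2)^2$. Here $\mathcal R_n\subset\mathbb Z^n$ is the lattice of vectors with sum zero.

### 1.2 Previous results

Let $\tilde B_n$ be the quotient of the braid group $B_n$ by the commutators of transversal half-twists. It was studied by Moishezon and by Teicher [Te].

To my knowledge, the conjectures were known only for particular families, through braid monodromy computations that involve $\tilde B_n$. These families include $\mathbb P^1\times\mathbb P^1$ and $\mathbb P^2$ (Moishezon, Teicher), complete intersections with $L=\mathcal O(1)$ (Robb), the surface $\mathbb F_1$, and, for the stabilized group, double covers of $\mathbb P^1\times\mathbb P^1$. See [ADKY, §4]. Friedman and Teicher [FT] proved Teicher's conjecture that $\pi_1(\mathbb P^2-D)$ is virtually solvable for a class of surfaces with suitable planar degenerations.

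The general results concerned quotients or related groups.

* For simply connected $X$, [ADKY, Theorem 1.5] gives a surjection $\operatorname{Ab}G^0\to(\mathbb Z^2/\Lambda)\otimes\mathcal R_n$.
* Liedtke [Li] computed the fundamental group of the Galois closure $X_{\rm gal}$ modulo the image of a subgroup $C^{\rm aff}$. This subgroup is generated by the commutators of disjoint generators and the braid relators of adjacent ones. He asked whether it is trivial.
* Shimada [Sh], motivated by the conjectures, described the fundamental group of the complement of the Grassmannian dual variety as a monodromy quotient of a subgroup of a surface braid group.

### 1.3 New results

**Theorem A.** *In the algebraic case, disjoint geometric generators commute in $\pi_1(\mathbb C^2-D)$, and hence in $\pi_1(\mathbb P^2-D)$. Thus $G=\pi_1(\mathbb C^2-D)$, and Conjecture 1.3 holds.*

To describe the group, let $\Pi$ be any group and $\mu\in\Pi$ a central element. View $\Pi\wr\mathfrak S_n$ as the group of permutations of $\Pi\times\{1,\dots,n\}$ that commute with left multiplication. For $a\in\Pi$ and $i\ne j$, let $t_{ij}(a)$ be the permutation
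$$(c,i)\mapsto(ca,j),\qquad(c,j)\mapsto(ca^{-1}\mu,i),\qquad(c,l)\mapsto(c,l)\quad(l\ne i,j).$$
The set $T$ of these elements is closed under conjugation. Define
$$\mathcal G_n(\Pi,\mu)=\big\langle\,[t],\ t\in T\ \big|\ [u]^{-1}[t][u]=[u^{-1}tu]\ \text{ for } t,u\in T\,\big\rangle .$$

**Theorem B.** *In either case, let $P\to X$ be the $(\mathbb C^*)^2$-bundle of pairs of nonzero vectors in $L$ and $K_X\otimes L^3$. Let $\Pi=\pi_1(P)$, and let $\mu$ be the class of the second fibre circle. Then*
$$G\cong\mathcal G_n(\Pi,\mu),$$
*and the geometric generators correspond to the elements $[t]$. Adjacent geometric generators satisfy $xyx=yxy$. The group $G^0$ is a central extension of the kernel of the product map $\Pi^n\to\Pi^{\rm ab}$.*

**Theorem C.** *In either case, suppose that $X$ is simply connected. Then:*

1. *$\operatorname{Ab}G^0\cong(\mathbb Z^2/\Lambda)\otimes\mathcal R_n$ as $\mathfrak S_n$-modules.*
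2. *$[G^0,G^0]\cong(\mathbb Z/2)^r$, where $r$ counts how many of the two classes $K_X$ and $K_X+L$ are divisible by $2$.*
3. *$G$ is a quotient of*
$$\tilde B_n^{(2)}=\{(x,y)\in\tilde B_n\times\tilde B_n:\theta(x)=\theta(y),\ \delta(x)=\delta(y)\},$$
*and each geometric generator is the image of a pair of half-twists with the same transposition as that generator.*

This proves Conjecture 1.6, with the exact commutator subgroup suggested in [ADKY]. Together with Theorem A, part 3 establishes property $(*)$ of [ADKY, §3] for all simply connected surfaces under (H).

**Corollary D.** *In the algebraic case:*

1. *$\pi_1(\mathbb C^2-D)$ and $\pi_1(\mathbb P^2-D)$ are virtually solvable if and only if $\pi_1(X)$ is. The same holds for virtual nilpotence.*
2. *Liedtke's group $C^{\rm aff}$ is trivial.*

The bundles called sufficiently ample in [Li] satisfy (H), so part 2 answers Liedtke's question for all of them. If moreover $X$ is simply connected, his computation now gives $\pi_1(X_{\rm gal})\cong(\mathbb Z/e)^{n-2}$, where $e$ is the divisibility of $L$. One cannot replace 3-jet ampleness by 2-jet ampleness, since $C^{\rm aff}\ne1$ for $(\mathbb P^2,\mathcal O(2))$ [Li].

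### 1.4 Method and conventions

The idea of [Te] is that one relation, the commutation of transversal half-twists, collapses the braid group to a virtually nilpotent group. We use it twice. Sections 2–4 show that an analogous collapse occurs in every stabilized group. Sections 5–6 show that a single fat point forces Teicher's relation, and that this is the one relation missing from a degeneration argument for Theorem A.

Groups act on the right, $x^y=y^{-1}xy$, and $[x,y]=x^{-1}y^{-1}xy$. Two elements *braid* if $xyx=yxy$. We use these standard facts:

* The fundamental group of the complement of a closed subvariety of a smooth irreducible variety surjects onto that of the variety. The kernel is normally generated by meridians of the divisorial components. Meridians of an irreducible hypersurface are conjugate.
* A dominant morphism of varieties is a topological fibre bundle over a dense Zariski open set.
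* (Zariski.) If a line meets a reduced affine hypersurface of degree $d$ in $d$ distinct points, its punctured fundamental group surjects onto that of the complement.

## 2. A recognition theorem

In this section $n\ge5$, and $G$ is any group generated by a conjugacy class $S$, with a surjection $\theta:G\to\mathfrak S_n$ that sends $S$ to transpositions.

Let $S_{ij}=S_{ji}$ be the set of elements of $S$ over $(ij)$. Let $G_1$ be the stabilizer of the letter $1$. Let $N_1\lhd G_1$ be generated by the $S_{ij}$ with $i,j\ne1$, and put $\Pi=G_1/N_1$. Assume:

* **(G1)** Disjoint elements of $S$ commute.
* **(G2)** Some two adjacent elements of $S$ braid.
* **(G3)** For some $x_0\in S_{12}$, the centralizer of $x_0$ in $G_1$ maps onto $\Pi$.
* **(G4)** $G$ is presented by the generators $S$ and the relations $x^y=z$ that hold among them.

By (G3), the class $\mu$ of $x_0^2$ is central in $\Pi$.

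**Lemma 2.1.** *Any two adjacent elements of $S$ braid.*

*Proof.* Let $S^1=\bigcup_jS_{1j}$, and say that elements of $S_{1j}$ have colour $j$. If $x_0^g\in S^1$, then $g$ or $x_0g$ lies in $G_1$. So $G_1$ acts transitively on $S^1$, and by (G3) so does $N_1$.

Write $x\sim y$ if $x,y\in S^1$ have different colours and braid. This defines a graph with three properties.

(a) *Each $x\in S_{1i}$ has a neighbour of every other colour.* By (G2) and conjugation, $x$ braids with an adjacent element. After conjugating by $x$ if necessary, that element lies in some $S_{1j}$. Conjugation by an element of $S_{jk}$, with $k\ne1,i,j$, fixes $x$ and changes the colour to $k$.

(b) *If $x\sim y\sim z$ have three different colours, then $x\sim z$.* The element $z'=z^y$ is disjoint from $x$ and braids with $y$. Hence $x^{z'}=x$ and $y^{z'}=yz'y^{-1}=z$.

(c) *The graph is connected.* By (a) and (G1), each generator of $N_1$ fixes a vertex of each component. So $N_1$ preserves each component, and it is transitive on vertices.

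Now let $x,w$ have different colours, and suppose that a shortest path between them has length greater than one. By (b), it uses only two colours. Choose $v\sim x$ of a third colour. Repeated use of (b) gives $v\sim w$, and then $x\sim w$, a contradiction. Every adjacent pair is conjugate to a pair in $S^1$. ∎

**Proposition 2.2.** *There is an isomorphism $G\cong\mathcal G_n(\Pi,\mu)$ over $\mathfrak S_n$ that takes $S$ onto the set of generators $[t]$.*

The proof follows the usual way of putting coordinates on groups with Steinberg-type relations. For generators of order two, related results appear in [RTV, Li].

*Proof.* **Step 1: a partial product.** For distinct $i,j,k$, and for $x\in S_{ij}$ and $y\in S_{jk}$, put
$$x*y=y^{-1}xy=xyx^{-1}\in S_{ik}.$$
The two formulas show that $*$ is bijective in each variable. If $z\in S_{kl}$ and $i,j,k,l$ are distinct, then $z$ commutes with $x$, so
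$$(x*y)*z=x^{yz}=x^{z^{-1}yz}=x*(y*z).$$

**Step 2: units.** We construct $e_{ij}\in S_{ij}$, for all ordered pairs, such that $e_{ij}*e_{jk}=e_{ik}$ for distinct $i,j,k$.

Choose the $e_{1j}$ arbitrarily. Let $j,k,l$ be distinct and different from $1$. Define $e_{jk}$ by $e_{1j}*e_{jk}=e_{1k}$. Multiplying on the left by $e_{1j}$ and cancelling shows that $e_{jk}*e_{kl}=e_{jl}$.

Define $e_{j1}$ by $e_{j1}*e_{1k}=e_{jk}$. Right multiplication by $e_{kl}$ shows that this is independent of $k$. Right multiplication by $e_{1l}$ and cancellation show that $e_{jk}*e_{k1}=e_{j1}$.

**Step 3: coordinates.** Attach a copy of $S_{ij}$ to each ordered pair $(i,j)$. These pairs are the vertices of the deleted product of the simplex on $n$ vertices. This is the cell complex whose cells are products of two disjoint faces. It is an $(n-2)$-sphere, so it is simply connected.

To its edges attach the bijections
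$$S_{ij}\to S_{ik},\ x\mapsto x*e_{jk},\qquad\qquad S_{jk}\to S_{ik},\ y\mapsto e_{ij}*y.$$
By associativity they are compatible on all triangles and squares. The triangle identities also show that opposite edges carry inverse maps.

Hence there are a set $\Gamma$, an element $1\in\Gamma$, and bijections $x_{ij}:\Gamma\to S_{ij}$ with $x_{ij}(1)=e_{ij}$ and
$$x_{ij}(a)*e_{jk}=x_{ik}(a)=e_{ij}*x_{jk}(a).$$
Define a product on $\Gamma$ by
$$x_{ij}(a)*x_{jk}(b)=x_{ik}(ab).\tag{1}$$
Associativity with a unit shows that this product is unchanged when one of $i,j,k$ is replaced by a fourth letter. So it is independent of $(i,j,k)$. It is associative, has unit $1$, and is bijective in each variable. Thus $\Gamma$ is a group.

**Step 4: an action.** Let $y=x_{jk}(b)=x_{kj}(b')$ act on $\Gamma\times\{1,\dots,n\}$ by
$$(a,j)\mapsto(ab,k),\qquad(a,k)\mapsto(ab',j),$$
and trivially elsewhere.

A relation $x^y=z$ involves at most four letters. Choose another letter $m$, and identify $(a,i)$ with $x_{mi}(a)$ for $i\ne m$. By (1) and (G1), the permutations attached to $x,y,z$ become conjugation by $x,y,z$. They also fix $\Gamma\times\{m\}$. So they satisfy the relation, and by (G4) we obtain a homomorphism
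$$\Phi:G\to\Gamma\wr\mathfrak S_n.$$
It is injective on $S$ by construction. The action of $G_1$ on $\Gamma\times\{1\}$ gives a homomorphism $\rho:\Pi\to\Gamma$.

**Step 5: $\rho$ is an isomorphism.** Put $r_1=1$ and $r_i=e_{1i}$ for $i>1$. For $y\in S_{ij}$, let $\varphi_{ij}(y)\in\Pi$ be the class of $r_iyr_j^{-1}$. If $y\in S$ fixes $i$, then $r_iyr_i^{-1}\in N_1$. Hence
$$\varphi_{ik}(x*y)=\varphi_{ij}(x)\varphi_{jk}(y).$$
Since $\varphi_{1j}(e_{1j})=1$, Step 2 gives $\varphi_{ij}(e_{ij})=1$ for all $i,j$. So $\varphi=\varphi_{ij}\circ x_{ij}$ is independent of $(i,j)$ and is a homomorphism $\Gamma\to\Pi$. It is onto by Schreier's lemma. Also $\rho\varphi(a)=\rho(x_{12}(a)e_{12}^{-1})=a$. So we may identify $\Gamma$ with $\Pi$.

In Step 4, $bb'$ is the class of $(r_jyr_j^{-1})^2$, which is conjugate in $G_1$ to $x_0^2$. Hence $bb'=\mu$ and $\Phi(x_{jk}(b))=t_{jk}(b)$. Thus $\Phi$ maps $S$ bijectively onto $T$, preserving conjugation, and (G4) finishes the proof. ∎

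## 3. The stabilized group satisfies the axioms

Return to the covers of §1.1, with $G$ the stabilized group and $S$ its set of geometric generators. We use the following known facts.

* $R$ is smooth, and $f$ has local model $(\xi^2,\eta)$ or $(\xi^3-\xi\eta,\eta)$ along $R$. The curve $D$ has only nodes and cusps, and $R\to D$ is injective away from the nodes. See [CF] in the algebraic case and [Au2, AK] in the symplectic case, where nodes may be negative.
* $\pi_1(\mathbb C^2-D)$ has a Zariski–van Kampen presentation on geometric generators. Each relation says that two conjugates of generators are equal, commute, or braid. The meridian of $\ell_\infty$ is central. See [ADKY, §2 and the proof of Lemma 2.3].

**Lemma 3.1.** *$R$ is connected, and the fundamental group of its normal circle bundle surjects onto $\pi_1(X-R)$.*

*Proof.* This is the Lefschetz theorem. The curve $R$ is the zero set of the Jacobian $\sigma$, a section of $K_X\otimes L^3$. It suffices to show that all critical points of $\log|\sigma|^2$ on $X-R$ have index at least $2$. For then the exterior of $R$ is built from a collar of its boundary by attaching handles of index at least $2$.

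In the algebraic case, $K_X+2L$ is globally generated by Reider's theorem [Re]. So $K_X+3L$ is ample. For a positively curved metric, the Levi form of $\log|\sigma|^2$ is negative definite, which gives the index bound.

In the symplectic case, $\sigma$ is asymptotically holomorphic and uniformly transverse to zero ([Au2]; [Au3, Definition 3.2 and Theorem 3.1]). So Donaldson's argument applies [Do, Au1]. At a critical point, $|\partial\sigma|=|\bar\partial\sigma|=O(k^{-1/2})$ in the rescaled metric. Transversality then bounds $|\sigma|$ from below. The Levi form therefore equals the negative definite curvature term up to $O(k^{-1/2})$. ∎

In particular $S$ is one conjugacy class. The map $\theta$ is onto, because its image is transitive and generated by transpositions. Axiom (G1) holds by definition.

**Axiom (G4).** Every defining relation of $G$, including those from $\mathcal K$, says that one generator conjugated by a word equals another generator. Such a relation follows from relations $x^y=z$ in $S$.

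**Axiom (G2).** It suffices that $D$ has a cusp. In the algebraic case, (H4) realizes the 3-jet $(\xi^3-\xi\eta,\eta)$, and a cusp persists under perturbation. In the symplectic case, the Euler characteristic count gives $3n-e(X)-e(R)$ cusps. This is positive for large $k$, since $e(R)\le2$.

**Axiom (G3).** Write $f^{-1}(D)=R\cup R'$. The stabilizer of $1$ in $\pi_1(\mathbb C^2-D)$ is $\pi_1(X-C-R-R')$. The geometric generators that fix $1$ are the meridians of $R'$. They generate a subgroup containing $\mathcal K$: if $x,y$ are disjoint, then one of them, say $y$, fixes $1$, so does $y^x$, and $[x,y]=(y^x)^{-1}y$. Therefore
$$G_1/N_1=\pi_1(X-C-R).$$

Let $D^0$ be the smooth affine part of $D$, and let $R^0=R\cap f^{-1}(D^0)$. The normal circle bundle of $R^0$ double covers that of $D^0$. The fibre class $x_0$ is central in the fundamental group of the latter bundle. So the former bundle gives a subgroup of $G_1$ that centralizes $x_0$. By Lemma 3.1, this subgroup maps onto $\pi_1(X-R)$.

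The kernel of $\pi_1(X-C-R)\to\pi_1(X-R)$ is generated by the meridians of $C$. They all equal the image $\nu$ of the central meridian of $\ell_\infty$. This proves (G3). The element $\mu$ is the meridian of $R$.

**Identification of $\Pi$.** The sections defining $C$ and $R$ give a homomorphism $\pi_1(X-C-R)\to\pi_1(P)$ over $\pi_1(X)$. It sends $\nu,\mu$ to the two fibre classes. In both groups, these two central elements generate the kernel of the surjection to $\pi_1(X)$.

By the homotopy exact sequence, the relations between them in $\pi_1(P)$ are $\nu^{C\cdot\alpha}\mu^{R\cdot\alpha}=1$ for $\alpha\in\pi_2(X)$. A sphere representing $\alpha$ and transverse to $C\cup R$ gives the same relation in $\pi_1(X-C-R)$. So the homomorphism is an isomorphism. In particular,
$$\pi_1(X)=1\quad\Longrightarrow\quad\Pi=\mathbb Z^2/\Lambda,\quad\nu=(1,0),\quad\mu=(0,1).\tag{2}$$

Lemma 2.1 and Proposition 2.2 now give Theorem B, except for its last sentence, which is proved next.

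## 4. The groups $\mathcal G_n(\Pi,\mu)$

Let $n\ge5$ and $\mathcal G=\mathcal G_n(\Pi,\mu)$, with $(\Pi,\mu)$ arbitrary. Write $x_{ij}(a)=[t_{ij}(a)]$. Disjoint generators commute, and $x_{ij}(a)^{x_{jk}(b)}=x_{ik}(ab)$. Define $\theta$, $\delta$ and $\mathcal G^0$ as before, and let $\Phi:\mathcal G\to\Pi\wr\mathfrak S_n$ be the natural map. The defining relations give
$$[t]^g=[t^{\Phi(g)}]\qquad(g\in\mathcal G).\tag{3}$$
So $\ker\Phi$ is central.

**Lemma 4.1.** *$\mathcal G^0$ is generated by the elements $x_{ij}(a)x_{ij}(b)^{-1}$, and $\Phi(\mathcal G^0)=\ker(\Pi^n\to\Pi^{\rm ab})$.*

*Proof.* These elements generate a normal subgroup of $\mathcal G$ contained in $\mathcal G^0$. The quotient has one generator for each transposition. The squares of these generators are central and conjugate, so they all equal one element $z$. Killing $z$ gives $\mathfrak S_n$, by the Coxeter presentation. Since $\delta(z)=2$, the map $(\theta,\delta)$ is injective on the quotient. This proves the first claim.

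The image of $x_{ij}(a)x_{ij}(b)^{-1}$ has entries $ab^{-1}$ at $i$ and $a^{-1}b$ at $j$. Such elements generate the stated kernel. ∎

This completes the proof of Theorem B.

**Proposition 4.2.** *Let $\Pi$ be abelian, written additively.*

1. *$\Phi$ induces an isomorphism $\operatorname{Ab}\mathcal G^0\cong\Pi\otimes\mathcal R_n$.*
2. *Suppose that $\Pi$ is generated by $\mu$ and one further element $\nu$. Then $[\mathcal G^0,\mathcal G^0]\cong(\mathbb Z/2)^r$, where $r$ is the number of homomorphisms $\chi:\Pi\to\mathbb Z/2$ with $\chi(\mu)=1$.*

*Proof.* Put $u_{ij}(a)=x_{ij}(a)x_{ij}(0)^{-1}$. Its image under $\Phi$ is the vector $a_{ij}$ with $a$ at $i$ and $-a$ at $j$. These elements play the role of the prime elements of [Te].

**(1)** Let $M=\operatorname{Ab}\mathcal G^0$. All squares of generators are congruent modulo $\mathcal G^0$, so they act in the same way on $M$. Each element in Lemma 4.1 commutes with one of these squares. So $\ker\theta$ acts trivially, and $M$ is an $\mathfrak S_n$-module.

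Conjugation by $x_{jk}(c)$ sends $x_{ij}(a)x_{ij}(b)^{-1}$ to $x_{ik}(a+c)x_{ik}(b+c)^{-1}$. The class of the result in $M$ cannot depend on $c$. It follows that the class $\bar u_{ij}(a)$ of $u_{ij}(a)$ is additive in $a$.

From $x_{ij}(a)=x_{ji}(\mu-a)$ we get $\bar u_{ji}=-\bar u_{ij}$. The transposition $(jk)$ takes $\bar u_{ij}$ to $\bar u_{ik}$, and hence takes $\bar u_{ji}$ to $\bar u_{ki}$.

Put $x=x_{ij}(0)$ and $u=u_{jk}(a)$. The equality $x^{x_{jk}(a)}=x_{ij}(a)^{x_{jk}(0)}$ gives $x_{ij}(a)=x^u$. So $u_{ij}(a)=u^{-1}\cdot xux^{-1}$, and
$$\bar u_{ij}(a)=-\bar u_{jk}(a)+\bar u_{ik}(a).$$
Thus the maps $\bar u_{in}$, for $i<n$, give a surjection $\Pi^{n-1}\to M$. Its composite with $M\to\Pi\otimes\mathcal R_n$ is an isomorphism. This proves (1).

**(2), upper bound.** The group $\Phi(\ker\theta)\subset\Pi^n$ is abelian and $\ker\Phi$ is central. So commutators define an alternating, $\mathfrak S_n$-invariant bilinear form $\beta$ on $\Phi(\ker\theta)$. Its values are central, and we write them additively.

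Put $c(a,b)=\beta(a_{12},b_{13})$. Then
$$c(a,b)=-c(b,a),\qquad\beta(a_{12},b_{34})=0,\qquad\beta(a_{12},b_{12})=2c(a,b).$$
The last identity uses $b_{12}=b_{13}-b_{23}$. So the values of $c$ generate $[\mathcal G^0,\mathcal G^0]$.

Take $x=x_{12}(0)$, $g=u_{13}(a)$ and $g'=g^x$. The vector $\Phi(gg')=(a,a,-2a,0,\dots)$ commutes with $\Phi(x)$. By (3), $gg'$ commutes with $x$. Hence
$$gg'=(gg')^x=g'g\,[g,x^2],$$
that is, $[g,g']=[g,x^2]$. The left side is $c(a,a)$. The element $z=x_{24}(0)$ commutes with $g$, and $\Phi(x^2z^{-2})=\mu_{14}$. So the right side is $c(a,\mu)$, and
$$c(a,a)=c(a,\mu).\tag{4}$$

Put $\epsilon_1=\nu$ and $\epsilon_2=\mu-\nu$. By (4), $c(\epsilon_1,\epsilon_2)=0$. So the commutator subgroup is generated by the two elements $c(\epsilon_i,\epsilon_i)$, each of order at most $2$. In particular $c$ factors through $\Pi/2\Pi$ in each variable.

**(2), lower bound.** Let $\chi(\mu)=1$. Then $\chi$ maps $\Pi\wr\mathfrak S_n$ to the signed permutation matrices, and each $t_{ij}(a)$ becomes a quarter turn in a coordinate plane.

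Such a quarter turn has a unique lift $(1\pm v_iv_j)/\sqrt2$ to $\operatorname{Spin}(n)$ with positive scalar part, where $v_1,\dots,v_n$ are the Clifford generators. These lifts are compatible with conjugation. They therefore define a homomorphism $\mathcal G\to\operatorname{Spin}(n)$. It sends $u_{1j}(a)$ to $\pm(v_1v_j)^{\chi(a)}$, and so
$$c(a,b)\mapsto(-1)^{\chi(a)\chi(b)}.\tag{5}$$

There are three cases.

* If $\mu\in2\Pi$, then $r=0$, and $c=0$ by (4).
* If $\mu\notin2\Pi$ and $\Pi/2\Pi\cong\mathbb Z/2$, then $r=1$. The commutator subgroup is generated by $c(\mu,\mu)$, which is nonzero by (5).
* If $\Pi/2\Pi\cong(\mathbb Z/2)^2$, then $r=2$, and the two characters form the basis dual to $\epsilon_1,\epsilon_2$. By (5), the two elements $c(\epsilon_i,\epsilon_i)$ are independent. ∎

**Proof of Theorem C.** Apply Proposition 4.2 to (2). The character $(m_1,m_2)\mapsto em_1+m_2 \pmod 2$ kills $\Lambda$ exactly when $eL+K_X+3L$ is divisible by $2$. Taking $e=0,1$ gives parts 1 and 2.

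For part 3, apply Proposition 2.2 to $\tilde B_n$, with $S$ the set of half-twists. Axiom (G1) is [ADKY, Lemma 3.3], and (G2) and (G4) are clear. The stabilizer of $1$ is generated by $\sigma_1^2,\sigma_2,\dots,\sigma_{n-1}$, where the $\sigma_i$ are the Artin generators. So (G3) holds, and $G_1/N_1$ is generated by $\mu$. The homomorphism $\sigma_i\mapsto t_{i,i+1}(0)$ to $\mathbb Z\wr\mathfrak S_n$, with central element $1$, shows that $\mu$ has infinite order. Hence
$$\tilde B_n\cong\mathcal G_n(\mathbb Z,1).$$

The two projections now give a map $\mathcal G_n(\mathbb Z^2,(1,1))\to\tilde B_n^{(2)}$. It is an isomorphism on the images of $(\theta,\delta)$. By Proposition 4.2 and its proof, it is an isomorphism on the abelianizations and on the commutator subgroups of the kernels of $(\theta,\delta)$. So it is an isomorphism.

Finally, sending the basis of $\mathbb Z^2$ to $\nu$ and $\mu-\nu$ gives a surjection $\mathcal G_n(\mathbb Z^2,(1,1))\to G$ that is onto on generators. ∎

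## 5. Teicher's relation in the space of maps

The rest of the paper concerns the algebraic case.

### 5.1 The fat point

Let $\mathcal M\subset\mathbb C^4$ be the set of $(a,b,c,d)$ for which
$$\xi^2+a\eta+c=0,\qquad\eta^2+b\xi+d=0\tag{6}$$
has four distinct solutions. This is the discriminant complement of the miniversal deformation of $\xi^2=\eta^2=0$. Its topology was studied in [Kn].

**Lemma 5.1.** *$\pi_1(\mathcal M)\cong\tilde B_4$, with meridians corresponding to half-twists. In particular, disjoint meridians commute.*

*Proof.* For $a\ne0$, eliminating $\eta$ gives the quartic
$$(\xi^2+c)^2+a^2(b\xi+d).$$
This identifies $\mathcal M\cap\{a\ne0\}$ with the product of $\mathbb C^*$ and the space of squarefree monic quartics without cubic term. Its fundamental group is $\mathbb Z\times B_4$.

Take a meridian of $\{a=0\}$ with $b=0$ and $c=d=-1$. The roots are $\pm\sqrt{1\pm a}$, so its class is $(1,\sigma_1^2\sigma_3^2)$. Hence $\pi_1(\mathcal M)$ is obtained from $B_4$ by making $\sigma_1^2\sigma_3^2$ central.

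By [Te, Lemma 1.2(b)], $\tilde B_4$ is obtained from $B_4$ by the single relation
$$\sigma_1^2\sigma_3^2=\sigma_2^2\sigma_4^2,$$
where $\sigma_1,\dots,\sigma_4$ are the half-twists along the sides of a quadrangle. The two sides of the relation are conjugate by a rotation, so centrality implies the relation. Conversely, the relation makes $\sigma_1^2\sigma_3^2$ commute with $\sigma_2$, so it implies centrality.

Half-twists with disjoint endpoints commute in $\tilde B_4$ [ADKY, Lemma 3.3]. ∎

### 5.2 The space of maps

Fix a general $s_0\in V$, with smooth zero curve $C$. Dividing by $s_0$, we also regard elements of $V$ as functions on $X-C$.

Let $W\subset V^2$ be the set of $g=(g_1,g_2)$ with no zero on $C$. Each $g\in W$ is a finite map $X-C\to\mathbb C^2$ of degree $n$. Let $U\subset W$ be the set of $g$ with $n$ distinct zeros, and put $\Sigma=W-U$. Permuting the zeros gives a map $\pi_1(U)\to\mathfrak S_n$.

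The hypersurface $\Sigma$ is irreducible, since it is the image of the irreducible variety $\{(g,p):g(p)=0,\ \det dg_p=0\}$.

A general point of $\Sigma$ has one zero of length two and no other multiple zero. Near such a point the family of zeros has the form $\xi^2=\tau(g)$, and $\Sigma=\{\tau=0\}$. So a holomorphic disc through the point is transverse to $\Sigma$ exactly when the total space of zeros over the disc is smooth.

For general $g$, with branch curve $D$, it follows that
$$\iota:\mathbb C^2-D\to U,\qquad v\mapsto g-v,$$
sends geometric generators to meridians of $\Sigma$ with the same transpositions.

Let $\Sigma_4\subset W$ be the set of $g$ whose zero scheme consists of one point isomorphic to $\operatorname{Spec}\mathbb C[\xi]/(\xi^4)$ and $n-4$ reduced points. Call $g\in W$ *good* if it has a connected open neighbourhood $\mathcal N\subset W$ such that any two disjoint meridians in $\pi_1(\mathcal N\cap U)$ commute in $\pi_1(U)$.

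**Lemma 5.2.** *$\Sigma_4$ is nonempty, and all its points are good.*

*Proof.* Suppose that $g$ has just one multiple zero $Z$, and that $V\to\mathcal O_Z$ is onto. Then $W$ is a versal deformation of the complete intersection $Z$. So near $g$, the pair $(W,\Sigma)$ is the product of a ball with the miniversal base and its discriminant [Lo, Chapter 6].

Fix $p\notin C$, and consider the affine space of $g\in V^2$ whose 2-jet at $p$ is $(\xi^2,\eta^2)$. By (H31), evaluation at any $q\ne p$ is onto on this space. By Bertini's theorem, a general member has no zero on $C$, and its zeros other than $p$ are reduced. By Nakayama's lemma its ideal at $p$ is $(\xi^2,\eta^2)$.

The family (6) is weighted homogeneous with positive weights, so its local and global discriminant complements have the same fundamental group. By Lemma 5.1, this member is good. The parameters $b=c=d=0$, $a\ne0$ give points of $\Sigma_4$ arbitrarily close to it. Goodness is an open condition, so $\Sigma_4$ contains a good point.

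By (H4), the product description applies at every point of $\Sigma_4$. The transverse slice is the weighted homogeneous discriminant of quartics, and $\Sigma_4$ corresponds to its origin. So goodness is locally constant on $\Sigma_4$.

It remains to show that $\Sigma_4$ is connected. The subschemes $Z\subset X-C$ isomorphic to $\operatorname{Spec}\mathbb C[\xi]/(\xi^4)$ form an irreducible variety. By (H4), the pairs $(g,Z)$ with $g|_Z=0$ form a vector bundle over it. The set $\Sigma_4$ is the image of the Zariski open subset where $g\in W$ and $g$ has at least $n-3$ distinct zeros. ∎

## 6. Proof of Theorem A

**Proposition 6.1.** *Disjoint meridians of $\Sigma$ commute in $\pi_1(U)$.*

We find a punctured line that carries all meridians fixing two given zeros, and then let those two zeros collide. Exactly one puncture escapes to infinity, and Lemma 5.2 handles it.

*Proof.* **Step 1: two marked zeros.** Let $W_2$ be the variety of triples $(g,p_1,p_2)$, where $g\in W$ and $p_1\ne p_2$ are reduced zeros of $g$. It is irreducible and étale over $W$. Let $U_2\subset W_2$ be the preimage of $U$.

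The hypersurface $W_2-U_2$ is irreducible. Indeed, it is the image of an open subset of
$$\{(g,p_1,p_2,q):\ p_1,p_2,q\text{ distinct},\ g(p_1)=g(p_2)=g(q)=0,\ \det dg_q=0\},$$
which is irreducible by (H211). Therefore:

> $(\dagger)$ The meridians of $\Sigma$ whose transpositions fix $p_1$ and $p_2$ are all conjugate in the subgroup $\pi_1(U_2)\subset\pi_1(U)$.

**Step 2: lines with normal image.** Let $\mathcal B$ be the variety of tuples $(g_2,p_1,p_2,J_1,J_2)$. Here $p_1\ne p_2$ are smooth points of the divisor $\{g_2=0\}$ outside $C$, and $0\ne J_i\in\bigwedge^2T^*_{p_i}X$.

Map $U_2$ to $\mathcal B$ by $J_i=(dg_1\wedge dg_2)_{p_i}$. These conditions are affine-linear in $g_1$. By (H22), $U_2$ is a Zariski open subset of a bundle of affine spaces $A_b$ over $\mathcal B$.

Over a dense Zariski open subset of $\mathcal B$, the map from $U_2$ is a fibre bundle, and the fundamental group of its total space surjects onto $\pi_1(U_2)$. So the fundamental group of a general fibre has normal image in $\pi_1(U_2)$. By Zariski's theorem, the same holds for the intersection of that fibre with a general line in $A_b$.

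A parametrized line in some $A_b$, with origin in $U_2$, has the form
$$z\mapsto\big((h+zw,\ g_2),\ p_1,p_2\big),$$
where $w\in V$ vanishes to order at least two at $p_1$ and $p_2$ along $Y=\{g_2=0\}$. Let $E\subset\mathbb C$ be the set of $z$ that map into $U_2$. Call the line *regular* if:

* (i) $Y$ is smooth and transverse to $C$;
* (ii) the divisor of $w|_Y$ is $2p_1+2p_2$ plus $n-4$ further distinct points, none of which lies on $C$ or is a zero of $h$;
* (iii) the critical points of $\phi=-h/w:Y\to\mathbb P^1$ are nondegenerate and lie outside $C$, and $\phi$ is injective on the union of its critical set and $Y\cap C$.

For a regular line, the zeros of $(h+zw,g_2)$ are $p_1$, $p_2$ and $\phi^{-1}(z)$. So $E$ is the complement of the critical values of $\phi$ and of $\phi(Y\cap C)$. We call these the *special values*. A small loop about a critical value is a meridian of $\Sigma$.

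Regularity is an open condition. The special values vary continuously and stay distinct, so the sets $E$ form a locally trivial family. Lines with normal image are dense. Hence:

> $(\ddagger)$ For every regular line, the image of $\pi_1(E)$ in $\pi_1(U_2)$ is normal.

**Step 3: the limiting line.** Take $(w_0,g_2)\in\Sigma_4$, with multiple zero $p$. Its differential is nonzero at every zero. By Bertini's theorem, after a general linear change of the pair, $Y=\{g_2=0\}$ is smooth and transverse to $C$. The divisor of $w_0|_Y$ is $4p$ plus $n-4$ distinct points, all outside $C$.

Choose $h_0$ general among the elements $h\in V$ that vanish to order at least two at $p$ along $Y$. It has order exactly two at $p$, and it does not vanish at the other zeros of $w_0|_Y$. By (H22) and (H211), the functions $h/w_0$ separate tangent vectors and points on $Y'=Y-\{w_0=0\}$. So the critical points of $\phi_0=-h_0/w_0$ on $Y'$ are nondegenerate and lie outside $C$.

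Moreover, $\phi_0$ takes distinct values at these critical points and the points of $Y\cap C$. To see this, follow one such point $q(h)$ as $h$ varies. The differential of $h\mapsto(h/w_0)(q(h))$ is evaluation at $q(h)$. Distinct points give distinct functionals, so no two of these values agree identically. Call the values $z_1,\dots,z_m$.

**Step 4: the collision.** Let $\xi$ be a coordinate on $Y$ at $p$. By (H4), the maps $V\to\mathcal O_Y/(\xi^2-t)^j$ are onto for $j=1,2$ and small $t$. So $h_0$ and $w_0$ extend to holomorphic families $h_t,w_t\in V$ such that, on $Y$ near $p$,
$$h_t=(\xi^2-t)\cdot(\text{unit}),\qquad w_t=(\xi^2-t)^2\cdot(\text{unit}).$$

The maps $\phi_t=-h_t/w_t:Y\to\mathbb P^1$ form a holomorphic family. Near $p$ we have $1/\phi_t=(\xi^2-t)\rho(\xi,t)$, with $\rho(0,0)\ne0$. This function has exactly one critical point near $p$. It is nondegenerate, lies at $\xi=O(t)$, and has value $-\rho(0,0)t+O(t^2)$.

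So for small $t\ne0$, the special values of $\phi_t$ are:

* values $z_1(t),\dots,z_m(t)$ that are holomorphic and distinct also at $t=0$;
* one more critical value $z_\infty(t)$, which tends to infinity as $t\to0$.

After a shift of its origin, the line $z\mapsto(h_t+zw_t,g_2)$, with marked zeros $\xi=\pm\sqrt t$, is therefore regular.

Let $\mathcal N$ be a neighbourhood of $(w_0,g_2)$ as provided by Lemma 5.2. Choose $M$ large and then $t_0>0$ small, so that for $|t|\le t_0$:

* $|z_j(t)|<M$ for $1\le j\le m$, and $|z_\infty(t)|>M$;
* $\Psi'(t,z):=(w_t+h_t/z,\ g_2)$ lies in $\mathcal N$ whenever $|z|\ge M$.

Put $\Psi(t,z)=(h_t+zw_t,\ g_2)$. We map loops into $U$ by $\Psi$, with base point $(t_0,M)$. Let $E$ be the punctured line at $t=t_0$, with marked zeros $p_1,p_2$.

Let $\gamma$ be the loop $|t|=t_0$, $z=M$. At $(0,M)$ the only multiple zero is a double zero at $p$, and the family $\xi^2=t$ is smooth. So $\gamma$ is a meridian of $\Sigma$ that exchanges $p_1$ and $p_2$.

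The group $\pi_1(E)$ is generated by the loops in $|z|\le M$, together with one meridian $y$ of $z_\infty(t_0)$ that lies in $|z|\ge M$. We show that $\gamma$ commutes with all of these in $\pi_1(U)$.

The punctured discs $\{|z|\le M\}-\{z_1(t),\dots,z_m(t)\}$ form a trivial bundle over the whole disc $|t|\le t_0$, with section $z=M$. For $t\ne0$ they map into $U$. So $\gamma$ commutes with the loops in $|z|\le M$.

On $|z|\ge M$ we have $\Psi=z\cdot\Psi'$, where $\mathbb C^*$ acts on $U$ by scaling the first component. Along both $\gamma$ and $y$, the coordinate $z$ has winding number zero about $0$. So $\Psi\gamma$ and $\Psi y$ are based homotopic to $M\cdot\Psi'\gamma$ and $M\cdot\Psi'y$. The loops $\Psi'\gamma$ and $\Psi'y$ are disjoint meridians in $\mathcal N\cap U$. They commute in $\pi_1(U)$ by the choice of $\mathcal N$. So $\gamma$ commutes with $y$.

**Step 5: conclusion.** The image of $\pi_1(E)$ commutes with $\gamma$ and contains $y$. By $(\ddagger)$ and $(\dagger)$, it contains every meridian disjoint from $\gamma$. Every meridian of $\Sigma$ is conjugate to $\gamma$, so the proposition follows. ∎

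It remains to pass from $U$ back to the plane. The next lemma uses the lifted monodromy, as in [Sh].

**Lemma 6.2.** *The kernel of $\iota_*:\pi_1(\mathbb C^2-D)\to\pi_1(U)$ is central.*

*Proof.* For $g\in W$, let $D_g$ be the push-forward of the ramification divisor of $[s_0:g_1:g_2]$. It is a plane curve of constant degree $d=L\cdot(K_X+3L)$. It does not contain $\ell_\infty$, because $C$ is reduced.

*We claim that $D_g$ is reduced outside a subset of codimension at least two in $W$.* At a general point of a ramification component, $dg$ has rank one and its image is tangent to the branch curve. So if $D_g$ is not reduced, one of the following holds.

* (a) There are infinitely many $p$ at which $dg$ has rank one and $d(\det dg)=0$.
* (b) There are infinitely many pairs $p\ne q$ with $g(p)=g(q)$, at which $dg_p$ and $dg_q$ have rank one and the same image.

By (H4), the condition at a point in (a) has codimension $3$ in $W$, while $p$ has two parameters. By (H22), the condition at a pair in (b) has codimension $2+2+1=5$, while $(p,q)$ has four parameters. Both incidence varieties therefore have dimension at most $\dim W-1$. The set of $g$ over which either has an infinite fibre has dimension at most $\dim W-2$. This proves the claim.

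Now let
$$\mathcal X=\{(g,v)\in W\times\mathbb C^2:v\notin D_g\}.$$
The map $(g,v)\mapsto(g-v,v)$ identifies $\mathcal X$ with $U\times\mathbb C^2$. Choose a dense Zariski open set $W^0\subset W$ over which $\mathcal X$ is a fibre bundle $\mathcal X^0$. The group $\pi_1(\mathcal X^0)$ acts on the fundamental group $\pi_1(\mathbb C^2-D)$ of the fibre, and loops in the fibre act by conjugation. It suffices to show that this action factors through $\pi_1(\mathcal X)=\pi_1(U)$.

Take a small disc $s\mapsto g^s$ transverse to a divisorial component of $W-W^0$ at a general point $g^0$. By the claim, some line $\ell\subset\mathbb C^2$ meets $D_{g^0}$ in $d$ distinct points. Choose $v\in\ell-D_{g^0}$.

The pointed spaces $(\ell-D_{g^s},v)$ form a trivial family over the whole disc. By Zariski's theorem, their fundamental groups surject onto those of $\mathbb C^2-D_{g^s}$. So the loop $(g^s,v)$, $|s|=\varepsilon$, acts trivially. Such loops normally generate the kernel of $\pi_1(\mathcal X^0)\to\pi_1(\mathcal X)$. ∎

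**End of the proof of Theorem A.** By Proposition 6.1 and Lemma 6.2, $\mathcal K$ is central in $\pi_1(\mathbb C^2-D)$.

Fix a geometric generator $x$. Let $H$ be the subgroup generated by $\mathcal K$ and the geometric generators disjoint from $x$. Then $y\mapsto[x,y]$ is a homomorphism from $H/\mathcal K$ to the abelian group $\mathcal K$.

By Theorem B, two adjacent generators that are both disjoint from $x$ braid modulo $\mathcal K$. So they are conjugate in $H/\mathcal K$. Any two generators disjoint from $x$ are joined by a chain of such adjacent pairs. Hence $[x,y]$ takes the same value for all generators $y$ disjoint from $x$. If $D$ has a node, this value is $1$.

To find a node, deform a point of $\Sigma_4$ to a map with two zeros of length two, using versality. By (H22), we can perturb its 1-jets so that both points remain zeros of rank one and the images of the two differentials are different. The two points are still folds, and their branch curves cross transversally. This persists for all nearby maps, so it holds for a general one. Thus $\mathcal K=1$. ∎

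**Proof of Corollary D.** Part 2 follows from Theorems A and B.

For part 1, the subgroup $\ker\theta$ has finite index in $\pi_1(\mathbb C^2-D)$. By (3) and Lemma 4.1, it is a central extension of a subgroup of $\Pi^n$ that surjects onto $\Pi$. The group $\Pi$ is a central extension of $\pi_1(X)$, and $\pi_1(\mathbb C^2-D)$ is a central extension of $\pi_1(\mathbb P^2-D)$. Virtual solvability and virtual nilpotence pass to subgroups, quotients, finite products and central extensions. ∎
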